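# An aspherical Boone–Higman theorem, and finitely presented simple groups of every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a finitely generated group with solvable word problem. We embed $G$ in a simple group whose classifying space is obtained from that of $G$ by attaching finitely many cells of dimensions one and two. Thus every finitely presented group with solvable word problem and cohomological dimension $n\ge2$ embeds in a finitely presented simple group of the same dimension. In particular, finitely presented simple groups exist in every dimension $n\ge 2$, which answers a question of Amir and Lazarovich.

## 1. Introduction

### Previous results

Amir and Lazarovich [1, Question 7.1] ask whether a finitely presented simple group can have cohomological dimension other than $2$ or $\infty$. The Burger–Mozes groups [2] have dimension $2$. Thompson-like simple groups and simple Kac–Moody groups over finite fields have infinite dimension. The simple lattices of [1] act on three-dimensional complexes, but are not known to be torsion-free. Fournier-Facio and Sun [3] embed every countable group of geometric dimension $n\ge2$ in a finitely generated simple group of dimension $n$, but their construction does not give finite presentations.

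Finitely generated subgroups of finitely presented simple groups have solvable word problem, by an observation of Kuznetsov. Boone and Higman [4] conjectured the converse; see the survey [5]. It was proved for hyperbolic groups in [6], using infinite-dimensional simple groups. Without simplicity, there are Higman embeddings that preserve two-dimensional asphericity [7] or achieve higher finiteness properties [8].

I understand that a proof of the Boone–Higman conjecture, with targets of type $F_\infty$, was announced by OpenAI in 2026. I have not been able to consult that work and use no result from it. I therefore claim no priority for Corollary D below.

### New results

**Theorem A.** *Let $G$ be a finitely generated group with solvable word problem, and let $K$ be a $K(G,1)$. One can attach finitely many $1$-cells and $2$-cells to $K$ to obtain an aspherical complex whose fundamental group $\Gamma$ is infinite and simple, and such that $G\to\Gamma$ is injective.*

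**Corollary B.** *The group $\Gamma$ has the following properties.*

1. *The inclusion $G\le\Gamma$ induces isomorphisms in homology and cohomology in degrees $\ge3$, with coefficients in any $\Gamma$-module. Moreover, $\operatorname{cd}\Gamma=\max\{2,\operatorname{cd}G\}$.*
2. *If $G$ is finitely presented, of type $F_n$, of type $F$, or torsion-free, then so is $\Gamma$.*

Here type $F$ means having a finite classifying space. So, for $n\ge 2$, a finitely presented group embeds in a finitely presented simple group of dimension at most $n$ if and only if it has solvable word problem and dimension at most $n$. For example, every torsion-free hyperbolic group embeds in a simple group of type $F$. Taking $G=\mathbb Z^n$ answers the question of [1].

**Corollary C.** *For every $n\ge2$ there is a simple group of cohomological dimension $n$ with a finite $n$-dimensional classifying space.*

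**Corollary D.** *Every finitely generated group with solvable word problem embeds in a finitely presented simple group.*

### Outline

The group $\Gamma$ is an amalgam $E*_CE'$ over a free group of rank six. We arrange that each reduced word conjugates some element of $C$, one syllable at a time, to another element of $C$. This forces simplicity.

The infinitely many relations needed are consequences of a finite presentation that simulates a counter machine. The machine must know which words lie outside $C$ in the group being constructed. We resolve this circularity by making $E$ an ascending HNN extension built in layers. A short word in one layer depends only on shorter words in the preceding layer, and Kleene's recursion theorem then supplies the machine.

Several ingredients have known origins. Twisted amalgams as simple groups go back to Camm [9]. Section 3 adapts the modular machines of Aanderaa and Cohen [10]. Relations (3) vary the Higman–Neumann–Neumann embedding. I recall the combination of the recursion theorem with a self-embedding from the OpenAI announcement.

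### Standard tools

We use the normal form theorems for amalgams and HNN extensions [11, Chapter IV], and the following facts. Write $W_e\subseteq\mathbb N$ for the recursively enumerable (r.e.) set with index $e$.

* A graph of aspherical complexes with $\pi_1$-injective edge maps is aspherical [12, Theorem 1B.11].
* From $e$ one can compute a deterministic counter machine that halts on input $j$ exactly when $j\in W_e$ [13].
* (Recursion theorem [14].) For each r.e. relation $\mathcal R(e,i)$ there is an $e$ with $W_e=\{i:\mathcal R(e,i)\}$.

Suppose $H'$ is obtained from $H$ by adding finitely many generators and relators. We call it an **aspherical extension** if $H\to H'$ is injective and attaching the corresponding cells to a $K(H,1)$ gives an aspherical complex. This does not depend on the choice of $K(H,1)$, and such extensions can be composed.

## 2. Token groups

A **token system** consists of a set $V$ of *stations* and an equivalence relation $\sim$ on $V\times\mathbb Z$. We require each class to be finite and to contain at most one point $(v,n)$ for each $v$. The classes $[v,n]$ are called *tokens*, and a token *visits* $v$ if it contains some $(v,n)$. Put $\tau_v(n)=\beta_v^n\alpha_v\beta_v^{-n}$ and
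$$\mathcal F=\big\langle \alpha_v,\beta_v\ (v\in V)\ \big|\ \tau_v(n)=\tau_{v'}(n')\text{ whenever }(v,n)\sim(v',n')\big\rangle .$$

Let $\Omega$ be the set of formal expressions
$$\beta_{v_k}^{e_k}\cdots\beta_{v_1}^{e_1}\cdot\theta\qquad(k\ge0,\ e_i\ne0,\ v_i\ne v_{i+1}),$$
where $\theta$ is a token that, if $k>0$, does not visit $v_1$. The free group $B$ on the $\beta_v$ acts on $\Omega$. The letter $\beta_v$ sends $[v,n]$ to $[v,n+1]$, and acts on every other expression by left multiplication and free reduction. Then
$$\mathcal F\cong F(\Omega)\rtimes B.$$
Indeed, $\alpha_v\mapsto[v,0]$ and $u\cdot[v,n]\mapsto u\tau_v(n)u^{-1}$, together with the identity on $B$, define mutually inverse homomorphisms.

Thus each element has a unique **normal form**: a reduced word in $\Omega$ followed by a reduced word in $B$. It is computable if equality of stations is decidable and tokens are computable.

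**Lemma 2.1.** *Let $U\subseteq V$, and for $v\in U$ let $I_v=i_v+m_v\mathbb Z$ with $m_v\ge1$. Suppose that*
$$v,v'\in U,\quad n\in I_v,\quad (v,n)\sim(v',n')\quad\Longrightarrow\quad n'\in I_{v'}.$$
*Define a token system on $U$ by pulling back $\sim$ along $(v,k)\mapsto(v,i_v+m_vk)$. Its group embeds in $\mathcal F$ by $\alpha_v\mapsto\tau_v(i_v)$, $\beta_v\mapsto\beta_v^{m_v}$. The image consists of the elements whose normal forms involve only powers of $\beta_v^{m_v}$ and tokens $[v,n]$, with $v\in U$ and $n\in I_v$.*

*Proof.* Distinct tokens of the new system give distinct tokens of the old one. By hypothesis, a new token visits $v\in U$ exactly when the corresponding old token does. So the homomorphism sends normal forms injectively to normal forms, multiplying exponents of $\beta_v$ by $m_v$. Its image is as described. ∎

The hypothesis always holds if every $I_v=\mathbb Z$. We then denote the image by $\mathcal F_U$.

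**Lemma 2.2.** *Choose a spanning tree on each token. The presentation of $\mathcal F$ with one relator for each edge of these trees is aspherical.*

*Proof.* Let $Y$ have one vertex, a loop for each $(v,n)$, and a $2$-cell identifying two loops for each tree edge. It collapses to a rose with one loop per token. The subrose $N_v$ on the loops $(v,n)$, $n\in\mathbb Z$, is therefore $\pi_1$-injective in $Y$. It also maps $\pi_1$-injectively to the rose $R_v$ on $\alpha_v,\beta_v$, by $(v,n)\mapsto\tau_v(n)$. The presentation complex is homotopy equivalent to the graph of spaces with centre $Y$, leaves $R_v$ and edge spaces $N_v$. ∎

For $Z\subseteq\mathbb Z$ we will use the group with two stations
$$T(Z)=\langle\alpha,\beta,\alpha',\beta'\mid\tau(n)=\tau'(n)\ (n\in Z)\rangle.$$

## 3. Machine groups

**Proposition 3.1.** *From an index of an r.e. set $W\subseteq\mathbb N$ one can compute:*

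* *an algorithm deciding a set $Z\subseteq\mathbb Z\setminus\{0\}$;*
* *a finite aspherical presentation of a torsion-free group $M$, and an embedding $T(Z)\le M$;*
* *algorithms for the word problem of $M$ and for membership in $T(Z)$.*

*For all $j\ge0$ and odd $u$, the set $Z$ satisfies:*

**(Z1)** *If $2^ju\in Z$, then $j\in W$.*

**(Z2)** *If $j\in W$, then $2^j3^su\in Z$ for all sufficiently large $s$.*

*Proof.* Take a counter machine with halting set $W$ and at least two counters. Index its counters by primes other than $3$, with the input in counter $2$. Make it begin by emptying the non-input counters.

Now add a clock counter, indexed by $3$. Before each step, the machine decrements the clock. If the clock is already empty, it enters a dead state having no instruction.

Represent the counters by the valuations of an integer $n$. Each instruction has one of two forms, for a prime $d$:

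* multiply $n$ by $d$ and go to a specified state;
* if $d\mid n$, divide by $d$ and go to one specified state, and otherwise go to another.

In the halting state, add the instruction $n\mapsto n+1$, without changing state. Allow all $n\in\mathbb Z$. Number the states $0,\dots,\sigma-1$, with $0$ initial, and encode the configuration $(q,n)$ by $q+\sigma n$. The machine becomes a finite set of rules
$$i+mk\longmapsto i'+m'k\qquad(k\in\mathbb Z),$$
with $m,m'\ge1$ and pairwise disjoint domains. They define a directed graph on $\mathbb Z$ with out-degrees at most one.

Let $\widehat Z$ be the component containing the line of halting configurations. It consists of the configurations that eventually reach that line. It contains no directed cycle, so it is a tree. It is also decidable. For $n\neq0$, the clock bounds the time available to reach the halting state. For $n=0$, only the state changes before halting.

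Put $Z=\{n:\sigma n\in\widehat Z\}$. We have $0\notin Z$, since the first emptying loop never ends on $0$. Properties (Z1) and (Z2) hold by construction.

By Lemma 2.1, the subgroup
$$A_{i,m}=\langle\tau(i),\beta^m,\tau'(i),\beta'^m\rangle\le T(\widehat Z)$$
has decidable membership and is a copy of $T(\{k:i+mk\in\widehat Z\})$. For each rule, $i+mk\in\widehat Z$ if and only if $i'+m'k\in\widehat Z$. Matching the four generators therefore gives an isomorphism $A_{i,m}\to A_{i',m'}$.

Let $M$ be the HNN extension of $T(\widehat Z)$ with one stable letter for each of these isomorphisms. It is torsion-free and contains $T(Z)=A_{0,\sigma}$. Britton's lemma gives both algorithms.

By Lemma 2.2, the graph of presentation complexes for this HNN extension is aspherical. It consists of:

* a finite $2$-complex $K_0$, with four relators for each stable letter;
* a $2$-cell $\rho_y$ for each vertex $y$ of $\widehat Z$;
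* a $3$-cell for each edge of $\widehat Z$.

The two edge maps for a rule send the relator numbered $k$ to the relators numbered $i+mk$ and $i'+m'k$, up to free reduction. We may therefore choose them so that the boundary of the $3$-cell for an edge $yy'$ passes exactly once over each of $\rho_y,\rho_{y'}$, and otherwise lies in $K_0$.

Choose a root $y_0$ of the tree $\widehat Z$. Working outwards from $y_0$, we obtain the whole space from $K_0\cup\rho_{y_0}$ by elementary expansions. Hence $K_0\cup\rho_{y_0}$ is a finite aspherical presentation complex for $M$. ∎

These algorithms halt on all inputs, even if $W$ is undecidable.

## 4. One layer

Fix $G$, a finite generating set, and an algorithm for its word problem. Put $X=\{a,b,c\}$.

A **pair** $(L,D)$ is a quotient $L$ of $F(X)$ together with a subgroup $D$. A *morphism* $(L,D)\to(L',D')$ is a homomorphism that is the identity on $X$ and maps $D$ into $D'$. An *algorithm for the pair* decides whether a word is trivial in $L$, and whether it lies in $D$.

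### The script

Fix a computable sequence $w_0,w_1,\dots$ of nonempty words over $X^{\pm1}$, the **script**, in which every finite sequence of nonempty words occurs consecutively infinitely often. Put $j_i=|w_0|+\dots+|w_{i-1}|$.

Let $\Sigma=\{-,0,1,2,+\}$ be a set of *types*. A **move** is a triple $(q,x,q')$ with $x\in X^{\pm1}$ and
$$(q,q')\in\{(-,1),(-,+),(0,1),(1,2),(2,0),(0,+),(1,+),(2,+)\}.$$
No member of this list has its reverse in the list.

If $w_i=x_1\cdots x_\ell$, put $q_0=-$, $q_\ell=+$, and $q_r=r\bmod3$ for $0<r<\ell$. Define
$$\mu(j_i+r-1)=(q_{r-1},x_r,q_r)\qquad(1\le r\le\ell).$$
This assigns a move $\mu(j)$ to every $j\ge0$.

Throughout Sections 4 and 5, fix an arbitrary index $e$. For each move $\mu$, apply Proposition 3.1 to
$$\{j:\mu(j)=\mu,\text{ and }j_i\le j<j_{i+1}\text{ for some }i\in W_e\}.$$
This gives $Z_\mu$ and $T(Z_\mu)\le M_\mu$, computably in $e$.

### The operator $\Phi$

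Given a pair $(L,D)$, put $L^+=L*G*\langle p\rangle$ and $D^+=D*\langle p\rangle$, where $p$ is a new free generator.

Define $Q(L)$ by adjoining to $L^+$ generators $\alpha_q,\beta_q$ for $q\in\Sigma$, the finite presentations of all the $M_\mu$, and the following relations. For each $\mu=(q,x,q')$, identify the four generators of $T(Z_\mu)$, in order, with
$$\alpha_q,\qquad\beta_q,\qquad x\alpha_{q'}x^{-1},\qquad x\beta_{q'}^2x^{-1}.\tag{1}$$
Write $\tau_q(n)=\beta_q^n\alpha_q\beta_q^{-n}$. Then $x^{-1}\tau_q(n)x=\tau_{q'}(2n)$ for $n\in Z_\mu$. Applying (Z2) to each letter of $w_i$ gives
$$w_i^{-1}\,\tau_-(2^{j_i}3^su)\,w_i=\tau_+(2^{j_{i+1}}3^su)\tag{2}$$
whenever $i\in W_e$, $u$ is odd, and $s$ is sufficiently large in terms of $i,u$.

List all the generators of $Q(L)$, including those of $L^+$, as $y_1,\dots,y_\nu$. Take new letters $\hat X=\{\hat a,\hat b,\hat c\}$, and put
$$z=\alpha_-\alpha_+^{-1},\qquad h_0=z\hat a^{50}z\hat a^{-50},\qquad h_k=y_k\hat a^{100}\quad(1\le k\le\nu).$$
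Define $\Phi(L)$ by adjoining $\hat X$ to $Q(L)$, with relations
$$\hat c\,(\hat b^k\hat a^{100}\hat b^{-k})\,\hat c^{-1}=\hat b^kh_k\hat b^{-k}\qquad(0\le k\le\nu).\tag{3}$$
These express every $y_k$ in terms of $\hat X$. We regard $\Phi(L)$ as a quotient of $F(X)$ via $x\mapsto\hat x$. Finally, put
$$P=\{p,\alpha_-,\beta_-,\alpha_+,\beta_+\},\qquad\Phi(D)=\langle D,P\rangle\le\Phi(L).$$
The added generators and relators do not depend on $(L,D)$, so $\Phi$ takes morphisms to morphisms.

Call $(L,D)$ **admissible** if the six letters of $X^{\pm1}$ are distinct in $L$ and, for each $i\in W_e$, the word $w_i$ is geodesic in $L$ and does not lie in $D$.

**Proposition 4.1.** *Let $(L,D)$ be admissible.*

**(a)** *$\Phi(L)$ is an aspherical extension of $L*G$, and is torsion-free if $L$ and $G$ are. It is an HNN extension of $Q(L)*F(\hat a,\hat b)$ with stable letter $\hat c$.*

**(b)** *$\Phi(D)=D*F(P)\le Q(L)$, and $\Phi(D)\cap L=D$.*

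**(c)** *An algorithm for $(\Phi(L),\Phi(D))$ can be computed from $e$ and an algorithm for $(L,D)$.*

*Proof.* **Step 1: tokens.** Let $V=L^+\times\Sigma$. For $g\in L^+$ and $\mu=(q,x,q')$, call $\epsilon=(g,\mu)$ an *edge* with ends $(g,q)$ and $(gx,q')$. Draw arrows
$$((g,q),n)\longrightarrow((gx,q'),2n)\qquad(n\in Z_\mu).$$
By (Z1), the $2$-adic valuation of $n$ determines $\mu$. So each point of $V\times\mathbb Z$ has at most one outgoing and one incoming arrow.

No move starts at type $+$. Hence each component is a single point or a finite path spelling a subword of one $w_i$, with $i\in W_e$. In the latter case we say that it *belongs to $i$*. Its integer coordinates are then nonzero multiples of $2^{j_i}$. Its $L^+$-coordinates form a geodesic, by admissibility, and so are distinct. The components therefore form a token system. Let $\mathcal F$ be its group.

Suppose a token visits both ends of $\epsilon=(g,\mu)$. The visits are consecutive, since the token is geodesic. Their types determine the direction of the arrow between them. Its letter is $x$, since the six letters are distinct in $L$. Thus the only identifications between the two ends are $n\leftrightarrow2n$ for $n\in Z_\mu$. Lemma 2.1, with progressions $\mathbb Z$ and $2\mathbb Z$, embeds $T(Z_\mu)$ as a subgroup $T_\epsilon\le\mathcal F$.

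**Step 2: the group $Q(L)$.** For each edge $\epsilon=(g,\mu)$, amalgamate a copy $M_\epsilon$ of $M_\mu$ with $\mathcal F$ along $T_\epsilon$. Let $\mathcal M$ be the fundamental group of this star of groups. The group $L^+$ acts on it by translating indices. Comparing presentations gives
$$Q(L)=\mathcal M\rtimes L^+.$$

The generators of $\mathcal M$ are the $\alpha_v,\beta_v$ and the generators of the $M_\epsilon$. Write a word in them as $f_0m_1f_1\cdots m_kf_k$, with $f_i\in\mathcal F$ and $m_i\in M_{\epsilon_i}$. We can decrease $k$ if $m_i\in T_{\epsilon_i}$, or if $\epsilon_i=\epsilon_{i+1}$ and $f_i\in T_{\epsilon_i}$. Call these operations **reductions**. If $k>0$ and no reduction applies, the element is not in $\mathcal F$.

**Step 3: the subgroup.** Put $U=D^+\times\{-,+\}$. Inside $Q(L)$ we have
$$\langle D,P\rangle=\mathcal F_U\rtimes D^+.\tag{4}$$
A token visiting two stations of $U$ would spell a whole $w_i$. This would give $w_i\in D^+\cap L=D$, contrary to admissibility. By Lemma 2.1, $\mathcal F_U$ is therefore free on the $\alpha_v,\beta_v$ with $v\in U$. So (4) is $D*F(P)$, and it meets $L$ in $D$. In particular, $z\ne1$.

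**Step 4: asphericity of $Q(L)$.** Attach the cells defining $Q(L)$ to a $K(L^+,1)$. Pass to the cover with fundamental group $\mathcal M$, and collapse the contractible preimage of $K(L^+,1)$. Up to homotopy, the result is the homotopy pushout of
$$\bigvee_vR_v\longleftarrow\bigvee_\epsilon R^4_\epsilon\longrightarrow\bigvee_\epsilon K_\epsilon.$$
Here $R_v$ is the rose on $\alpha_v,\beta_v$, $R^4_\epsilon$ is the rose on the four generators of $T_\epsilon$, and $K_\epsilon$ is the finite aspherical complex for $M_\epsilon$.

Each map $R^4_\epsilon\to K_\epsilon$ extends over the presentation complex $Y_\epsilon$ of $T(Z_\mu)$. So we can form the pushout in two stages. Attaching the $Y_\epsilon$ to $\bigvee R_v$ gives the presentation complex of $\mathcal F$ with one relator per arrow. This complex and all the $Y_\epsilon$ are aspherical by Lemma 2.2. Attaching the $K_\epsilon$ along the $Y_\epsilon$ then gives, up to homotopy, the graph of spaces for the star in Step 2. It is aspherical.

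**Step 5: the HNN extension.** Put $S=Q(L)*F(\hat a,\hat b)$. Consider either of the families
$$\{\hat b^k\hat a^{100}\hat b^{-k}\}_{k},\qquad\{\hat b^kh_k\hat b^{-k}\}_{k}.$$
A **standard word** is a reduced word in one of these families, written out in the generators of $S$.

No letter $\hat a^{\pm1}$ cancels when a standard word is put in free product normal form. Indeed, $z\neq1$, and powers of different members of a family are separated by nonzero powers of $\hat b$. Consequently:

* each family freely generates a subgroup of $S$;
* a standard word has the least possible number of letters $\hat a^{\pm1}$ among words representing its element;
* a standard word has at most $1/25$ as many letters from $Q(L)$ as letters $\hat a^{\pm1}$.

Thus (3) defines an HNN extension along free groups, with one relator per basis element. This completes (a) and (b).

**Step 6: algorithms.** An algorithm for $(L,D)$ gives one for $(L^+,D^+)$. Tokens are computable because the $Z_\mu$ are decidable. We can therefore compute normal forms in $\mathcal F$, and test membership in $T_\epsilon$ and $\mathcal F_U$ by Lemma 2.1. Together with Proposition 3.1, this makes the reductions of Step 2 effective. Using (4), we can decide triviality and membership in $\Phi(D)$ for elements of $Q(L)$.

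Membership in either associated subgroup of $S$ is decidable, since Step 5 leaves only finitely many standard words to test. Britton reduction and free product reduction now prove (c). ∎

The program constructed in (c) is defined for every $e$ and every input program. Admissibility is used only to prove that it halts and is correct.

## 5. Short words depend on shorter words

The *height* of a token is the largest $|n|$ among its points $(v,n)$.

**Lemma 5.1.** *There is a nondecreasing function $f_e:\mathbb N\to\mathbb N$, computable uniformly in $e$, with the following property. For any admissible pair, if a word of length at most $r$ in the generators of $\mathcal M$ represents an element of $\mathcal F$, then all tokens in its normal form have height at most $f_e(r)$.*

*Proof.* In this proof, all bounds are computable from $e$ and independent of the pair.

The height of $[v,n]$ is bounded in terms of $|n|$. Indeed, if the token belongs to $i$, then $2^{j_i}\le|n|$ and its height is at most $2^{|w_i|}|n|$.

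Consider a word of length $r$ in the generators of $\mathcal F$. Its normal form has at most $r$ letters from $\Omega$. Each is obtained from some $[v,0]$ by applying at most $r$ generators of $B$ or their inverses. Iterating the preceding bound therefore bounds the heights of its tokens. If the element lies in $T_\epsilon$, Lemma 2.1 then bounds its length in the four generators of $T_\epsilon$.

There is also such a bound for elements of $T_\epsilon$ that have length at most $r$ in $M_\epsilon$. To compute it, apply Proposition 3.1 to the finitely many words of that length in the finitely many groups $M_\mu$.

Thus the length of a word after one reduction is bounded in terms of its previous length. At most $r$ reductions turn the given word into a word in the generators of $\mathcal F$. Its length, and hence the heights in its normal form, are bounded in terms of $r$. ∎

Call a morphism $(L,D)\to(L',D')$ **$R$-faithful** if every word of length at most $R$ that is trivial in $L'$ is trivial in $L$, and every such word that lies in $D'$ lies in $D$. We use the same term for the induced maps on $(L^+,D^+)$ and $(Q(L),\Phi(D))$, with their given generators. Every morphism is $0$-faithful.

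**Proposition 5.2.** *Suppose that*
$$2^{j_i}>f_e(|w_i|)\qquad\text{for every }i\in W_e.\tag{5}$$
*If $\pi:(L,D)\to(L',D')$ is an $R$-faithful morphism of admissible pairs, then $\Phi(\pi)$ is $(R+1)$-faithful.*

*Proof.* Primes denote objects built from $(L',D')$. We write $\pi$ for all induced maps.

**Step 1: free products.** Take a word of length at most $R$ in the generators of $L^+$. Reduce it in $L'^+$ by deleting trivial syllables. Each deletion is also valid in $L^+$. It follows that $(L^+,D^+)\to(L'^+,D'^+)$ is $R$-faithful.

**Step 2: if $8r\le R$, then $Q(L)\to Q(L')$ is $r$-faithful.** We may assume $r\ge1$. Let $V_\rho$ be the set of stations $(g,q)$ with $|g|\le\rho$. Let $\mathcal M_\rho$ be generated by $\mathcal F_{V_\rho}$ and the $M_\epsilon$ for edges with both ends in $V_\rho$. By the normal form theorem, $\mathcal M_\rho$ is the corresponding star of groups, and
$$\mathcal M_\rho\cap\mathcal F=\mathcal F_{V_\rho}.$$

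By Step 1, $\pi$ gives a bijection $V_{2r}\to V'_{2r}$. It also gives a bijection on edges with both ends in these sets, and maps $U\cap V_{2r}$ onto $U'\cap V'_{2r}$.

Suppose two points over $(g,q),(h,q')\in V_{2r}$ have images in the same token. The segment of that token between them has a geodesic label $w$, so $|w|\le4r$. The equation $gwh^{-1}=1$ has length at most $8r$, so it already holds in $L^+$. The two original points are therefore in the same token. By Lemma 2.1, $\pi$ maps $\mathcal F_{V_{2r}}$ isomorphically onto $\mathcal F'_{V'_{2r}}$. Hence
$$\pi:\mathcal M_{2r}\longrightarrow\mathcal M'_{2r}\quad\text{is an isomorphism.}\tag{6}$$

A word of length at most $r$ in $Q(L)$ can be written as $m\ell$. Here $\ell\in L^+$ has length at most $r$, and $m$ has length at most $r$ in the generators of $\mathcal M_r$. If $\pi(m\ell)=1$, then $m\ell=1$ by Step 1 and (6).

Suppose instead that $\pi(m\ell)\in\Phi(D')$. By (4) and Step 1, we have $\ell\in D^+$ and
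$$\pi(m)\in\mathcal F'_{U'}\cap\mathcal F'_{V'_r}.$$
Every $\beta_v$ in the normal form of $\pi(m)$ thus has $v\in U'\cap V'_r$. Every token in it visits both $U'$ and $V'_r$. If such a token belongs to $i$, then (5) and Lemma 5.1 give
$$f_e(|w_i|)<2^{j_i}\le f_e(r),$$
so $|w_i|<r$. Each token in the normal form therefore visits $U'\cap V'_{2r}$; this is also clear for one-point tokens.

By Lemma 2.1, $\pi(m)$ lies in $\mathcal F'_{U'\cap V'_{2r}}=\pi(\mathcal F_{U\cap V_{2r}})$. Now (6) gives $m\in\mathcal F_U$, so $m\ell\in\Phi(D)$.

**Step 3: the HNN extension.** Put $r_0=\lfloor(R+1)/25\rfloor$. Since $16r_0\le R$, the map $Q(L)\to Q(L')$ is $2r_0$-faithful.

Let $w$ be a word of length at most $R+1$ in $\hat X$. Perform Britton reduction in $\Phi(L')$, replacing each pinch $\hat c^{\pm1}u\hat c^{\mp1}$ by the appropriate standard word and making no other cancellations. The properties of standard words show that two conditions persist:

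* there are at most $R+1$ letters $\hat a^{\pm1}$ in total;
* each maximal $\hat c$-free segment has at most $1/25$ as many letters from $Q$ as letters $\hat a^{\pm1}$.

At a pinch, let $u'$ be the standard word equal to $u$ in $S'$, in the relevant family. Both $u$ and $u'$ have at most $r_0$ letters from $Q$. Reducing $uu'^{-1}$ in the free product, as in Step 1, shows that $u=u'$ in $S$. So every replacement is also valid in $\Phi(L)$.

If $w$ represents an element of $Q(L')$, the process removes every $\hat c^{\pm1}$. Free product reduction then gives a word of length at most $r_0$ in the generators of $Q$, equal to $w$ in both groups. Step 2 proves both required implications. ∎

## 6. Choosing the machine

For any $e$, define
$$(L_0,D_0)=(F(X),1),\qquad(L_{k+1},D_{k+1})=(\Phi(L_k),\Phi(D_k)).$$
There is a morphism $\pi_0:(L_0,D_0)\to(L_1,D_1)$. Applying $\Phi$ repeatedly gives morphisms $\pi_k:(L_k,D_k)\to(L_{k+1},D_{k+1})$.

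**Proposition 6.1.** *There is an $e$ such that:*

1. *every $(L_k,D_k)$ is admissible;*
2. *if $w$ is geodesic in every $L_k$ and lies in no $D_k$, then $i\in W_e$ for all sufficiently large $i$ with $w_i=w$.*

*Proof.* Start with free reduction and iterate Proposition 4.1(c). This gives programs $\mathcal A_{e,k}$, computably in $e,k$. The program $\mathcal A_{e,k}$ is a correct algorithm for $(L_k,D_k)$ provided all the earlier pairs are admissible.

Let $\mathcal R(e,i)$ be the conjunction of these conditions:

* $2^{j_i}>f_e(|w_i|)$;
* for each $k\le2|w_i|$, the program $\mathcal A_{e,k}$ halts and reports that $w_i\notin D_k$, and that $w_iu^{-1}\ne1$ for every word $u$ shorter than $w_i$.

This relation is r.e. By the recursion theorem, choose $e$ with $W_e=\{i:\mathcal R(e,i)\}$. Then (5) holds.

We prove assertion 1 by induction. Suppose all pairs with index less than $k$ are admissible. Then $\mathcal A_{e,l}$ is correct for $l\le k$. By Proposition 5.2 and induction on $l$, the map $\pi_l$ is $l$-faithful for $l<k$. Hence $L_l\to L_k$ is $l$-faithful for $l\le k$.

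Let $i\in W_e$, and put $l=2|w_i|$. If $k\le l$, then $\mathcal R(e,i)$ says that $w_i$ is geodesic in $L_k$ and lies outside $D_k$. If $k>l$, it says this in $(L_l,D_l)$, and $l$-faithfulness transfers both statements to $(L_k,D_k)$.

Finally, the six letters are distinct in $L_k$. This is clear for $k=0$, and follows from Proposition 4.1(a) otherwise. So $(L_k,D_k)$ is admissible.

All the programs $\mathcal A_{e,k}$ are therefore correct. Assertion 2 follows because $j_i\to\infty$. ∎

Fix this $e$, and define
$$E=E(G)=\langle\Phi(F(X)),t\mid t^{-1}xt=\hat x\ (x\in X)\rangle.$$
This adds finitely many generators and relators to $G$. Let $\chi:E\to\mathbb Z$ send $t$ to $1$ and every other generator to $0$. Put
$$\Lambda=\langle X\rangle,\qquad C=\langle t,P\rangle.$$
All generators other than $t$ lie in $\langle\hat X\rangle=t^{-1}\Lambda t$. Thus $\ker\chi$ is the increasing union of the groups $t^{-k}\Lambda t^k$.

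**Proposition 6.2.**

1. *$E$ is an aspherical extension of $G$, and is torsion-free if $G$ is.*
2. *$C$ is free on $\{t\}\cup P$.*
3. *Neither $a$ nor $a^2$ lies in $C$, and $C$ contains no nontrivial normal subgroup of $E$.*
4. *The normal closure of $z$ is $\ker\chi$.*
5. *Each $g\in\Lambda\setminus C$ is represented by a nonempty word $w$ such that $i\in W_e$ for all sufficiently large $i$ with $w_i=w$.*

*Proof.* Attach the cells defining $E$ to a $K(G,1)$, and take the infinite cyclic cover associated with $\chi$. It is a chain of copies, indexed by $\mathbb Z$, of the complex for $\Phi(F(X))$. A cylinder joins the rose $\hat X$ in copy $k$ to the rose $X$ in copy $k+1$.

Let $K_{[m,n]}$ consist of copies $m,\dots,n$ and the cylinders between them. By Propositions 4.1 and 6.1, it is aspherical with fundamental group $L_{n-m+1}$. Each of its copies of $G$ embeds. The subgroup $D_{n-m+1}$ is free on its copies of $P$, which map to $t^{-k}Pt^k$ for $m\le k\le n$.

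The cover is the increasing union of these complexes. So it is aspherical, $G$ embeds in $E$, and the union of the sets $t^{-k}Pt^k$, $k\in\mathbb Z$, freely generates $C\cap\ker\chi$. If $G$ is torsion-free, so are all the $L_k$, and hence so are $\ker\chi$ and $E$. This proves assertions 1 and 2.

For assertion 3, suppose a word in copy $0$ represents an element of $C$. It then lies in $D_{n-m+1}\le\pi_1K_{[m,n]}$ for some $m\le0\le n$. Write $\pi_1K_{[m,0]}=\Phi(L)$. Repeated use of Proposition 4.1(b) shows that the word lies in $Q(L)\le\Phi(L)$.

Since $Q(L)*F(\hat a,\hat b)$ embeds in $\Phi(L)$, it follows that $C$ contains none of
$$\hat a,\qquad\hat a^2,\qquad\hat ag\hat a^{-1}\quad(1\ne g\in\Lambda).$$
Conjugating by $t$ gives $a,a^2\notin C$.

If $1\neq N\le C$ were normal in $E$, then $1\ne[N,C]\le N\cap\ker\chi$. Conjugating by a power of $t$ would give $1\neq g\in N\cap\Lambda$. But then $\hat ag\hat a^{-1}\in N\setminus C$, a contradiction.

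For assertion 4, setting $z=1$ kills $h_0$. Relations (3) then kill $\hat a^{100}$, and hence every $y_k$. In particular they kill $X$, and so all of $\ker\chi$.

For assertion 5, take a geodesic word $w$ for $g$ in $\Lambda$. For $k\geq 1$, the map $L_k=\pi_1K_{[-k,-1]}\to E$ sends the three marked generators to $X$, and sends $D_k$ into $C$. The same holds for $L_0\to E$. Thus $w$ is geodesic in every $L_k$ and lies in no $D_k$. Apply Proposition 6.1. ∎

## 7. The simple group

*Proof of Theorem A.* Construct $E=E(G)$ and $E'=E(1)$ using the same script, each with its own index $e$. Primes now refer to $E'$. Identify the free groups $C$ and $C'$ by
$$t=t',\qquad p=p't',\qquad\alpha_\pm=\alpha'_\mp,\qquad\beta_\pm=\beta'_\mp,$$
and put
$$\Gamma=E*_CE'.$$
The group $E'$ has a finite aspherical presentation, and the amalgamation adds six relators along a free basis. So $\Gamma$ is an aspherical extension of $G$. It is infinite, and is torsion-free if $G$ is.

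Let $1\ne N\trianglelefteq\Gamma$. We write $\equiv$ for equality modulo $N$, and show that $N=\Gamma$.

**Step 1: a convenient element of $N$.** By Proposition 6.2(3), $N$ contains an element outside $C$. If its reduced length is odd, its first and last syllables lie in the same factor. Its commutator with an element of the other factor outside $C$ then has positive even reduced length. Inverting if necessary, we obtain
$$\gamma=g_1\cdots g_{2r}\in N\qquad(r\ge1),$$
with odd-numbered syllables in $E\setminus C$ and even-numbered syllables in $E'\setminus C$.

The map $(\chi,\chi'):C\to\mathbb Z^2$ is onto, since $t\mapsto(1,1)$ and $p\mapsto(0,1)$. Working from left to right, replace $(g_k,g_{k+1})$ by $(g_kh,h^{-1}g_{k+1})$ for suitable $h\in C$. This puts each syllable in $\ker\chi$ or $\ker\chi'$, as appropriate; at the last step, surjectivity lets us correct both remaining syllables.

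After conjugating by a power of $t=t'$, the syllables lie alternately in $\Lambda\setminus C$ and $\Lambda'\setminus C$.

**Step 2: passing a token through $\gamma$.** Choose words for the syllables by Proposition 6.2(5). They occur consecutively in the script as $w_i,\dots,w_{i+2r-1}$, with $i$ as large as we wish. Take $i$ large, then take $s$ large, and put $n_k=2^{j_{i+k}}3^s$. By (2) and the amalgamation,
$$g_1^{-1}\tau_-(n_0)g_1=\tau_+(n_1)=\tau'_-(n_1),$$
$$g_2^{-1}\tau'_-(n_1)g_2=\tau'_+(n_2)=\tau_-(n_2),$$
and so on. Hence $\gamma^{-1}\tau_-(n_0)\gamma=\tau_-(n_{2r})$.

Since $\gamma\in N$ and $n_{2r}\ne n_0$, the element $\alpha_-$ commutes modulo $N$ with a nonzero power of $\beta_-$. The same argument for $\gamma^{-1}$, which starts in $E'$, gives this for $\alpha'_-=\alpha_+$ and $\beta'_-=\beta_+$. So there is an $m\ge1$ such that
$$\tau_\pm(n)\equiv\alpha_\pm\qquad\text{whenever }m\mid n.\tag{7}$$

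**Step 3: the quotient is trivial.** Write $m=2^ku$ with $u$ odd, and let $g\in\Lambda\setminus C$. By Proposition 6.2(5), some $w_i$ with $i\in W_e$ and $j_i\ge k$ represents $g$. Equations (2) and (7) give
$$g^{-1}\alpha_-g\equiv\alpha_+.$$
Taking $g=a$ and $g=a^2$ shows that $a$ commutes with $\alpha_+$ modulo $N$. Therefore $\alpha_-\equiv\alpha_+$.

Thus $N$ contains both $z$ and $z'=z^{-1}$. By Proposition 6.2(4), it contains $\ker\chi$ and $\ker\chi'$. In particular it contains $p$ and $p'$, and hence $t=p'^{-1}p$. So $N=\Gamma$. ∎

*Proof of the corollaries.* The pair $(K(\Gamma,1),K)$ has relative cells only in dimensions one and two. Its long exact sequences give the isomorphisms in Corollary B, and hence $\operatorname{cd}\Gamma\le\max\{2,\operatorname{cd}G\}$. Equality holds because $G\le\Gamma$, and because groups of cohomological dimension at most one are free (Stallings–Swan).

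The finiteness assertions hold because only finitely many cells are attached. Torsion-freeness was proved above. This gives Corollary B. Taking $K$ to be the $n$-torus gives Corollary C.

Finally, Clapham [15] proved that every finitely generated group with solvable word problem embeds in a finitely presented group with solvable word problem. Applying Theorem A to that group gives Corollary D. ∎
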